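# Global small solutions for a viscous fluid and an undamped elastic body with a curved moving interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free boundary problem for an incompressible Navier–Stokes fluid coupled to a linearly elastic body with damping coefficient $\alpha\ge0$. We prove global existence and uniqueness for small data when the interface has an arbitrary smooth shape. The smallness threshold is independent of $\alpha$, and $\alpha=0$ is allowed. The body may be clamped (wave equation or Lamé system) or float freely (wave equation). For $\alpha>0$ the solution decays like $\mathrm e^{-\sigma\alpha t}$, which is the optimal order in $\alpha$. For $\alpha=0$ the fluid and the interface come to rest, and the body converges to a single pressure wave.

## 1. The problem and the results

### 1.1 Setting

Let $\Omega$ be a smooth bounded domain in $\mathbb R^3$ or $\mathbb T^2\times\mathbb R$. A smooth closed surface $\Gamma\subset\Omega$ separates it into connected open sets $F$ (fluid) and $S$ (solid). Put $\Gamma_F=\partial F\cap\partial\Omega$ and $\Gamma_S=\partial S\cap\partial\Omega$, and assume $\Gamma_F\neq\emptyset$. The solid is *clamped* if $\Gamma_S\ne\emptyset$ and *floating* otherwise.

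The displacement solves
$$w_{tt}+\alpha w_t-\operatorname{div}(\mathsf C\nabla w)=0\ \text{ in }S,\qquad w=0\ \text{ on }\Gamma_S .$$
The fluid solves the incompressible Navier–Stokes equations with stress $\nu(\nabla u+\kappa\nabla u^T)-p\mathbb I$, where $\nu>0$ and $\kappa\in\{0,1\}$, and $u=0$ on $\Gamma_F$. Velocities and tractions agree on the moving interface $(\mathrm{id}+w)(\Gamma)$.

The constant tensor $\mathsf C$ is symmetric, and $e(w,\varphi)=\int_S\mathsf C\nabla w:\nabla\varphi$ is assumed to satisfy
$$e(\varphi,\varphi)\gtrsim\|\nabla\varphi\|_{L^2(S)}^2\quad\text{on }V_S=\{\varphi\in H^1(S)^3:\varphi|_{\Gamma_S}=0\}.\tag{1.1}$$
This holds for the wave equation ($\mathsf C=\mathrm{Id}$) in both cases. By Korn's inequality it holds for the Lamé system in the clamped case.

We write $\|\cdot\|_k$ for $H^k$ norms, $(\cdot,\cdot)$ for $L^2$ products, and $\langle q\rangle$ for the mean over $F$. Suprema in time are essential suprema.

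As in Coutand [C], we parametrize the fluid domain by an extension of the interface displacement. Let $Eb$ be harmonic in $F$ and in $S$, equal to $b$ on $\Gamma$, and zero on $\partial\Omega$. For a vector field $\xi$ put
$$J=\det(\mathbb I+\nabla\xi),\qquad A=\operatorname{cof}(\mathbb I+\nabla\xi),\qquad \operatorname{div}_\xi\varphi=A:\nabla\varphi\ \text{ in }F,$$
$$a_\xi(v,\varphi)=\nu\int_FJ^{-1}(\nabla v\,A^T+\kappa A\,\nabla v^T):(\nabla\varphi\,A^T).$$
For $\varphi\in V=H^1_0(\Omega)^3$ let
$$\mathcal L_\xi(v,q,w)[\varphi]=(Jv_t,\varphi)_F+a_\xi(v,\varphi)-(q,\operatorname{div}_\xi\varphi)_F+(w_{tt}+\alpha w_t,\varphi)_S+e(w,\varphi).$$
Let $(v,q)=(u,p)\circ(\mathrm{id}+\xi)$, and let $U$ equal $v$ on $F$ and $w_t$ on $S$. The problem is
$$U\in V,\qquad \mathcal L_\xi(v,q,w)=(f,\cdot)_F,\qquad\operatorname{div}_\xi v=0,\tag{1.2}$$
$$\xi=E(w|_\Gamma),\qquad f=-\nabla v\,A^T(v-\xi_t).\tag{1.3}$$

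Set
$$Y=\|v\|_3+\|v_t\|_2+\|v_{tt}\|_0+\|q\|_2+\|q_t\|_1+\|\nabla w\|_2+\|w_t\|_2+\|w_{tt}\|_1+\|w_{ttt}\|_0,$$
$$D=\|v\|_1+\|v_t\|_1+\|v_{tt}\|_1 .$$
Let $c(t)$ be the mean of $w$ over $\Gamma$ in the floating case, and $c=0$ in the clamped case. In both cases $\|w-c\|_0\lesssim\|\nabla w\|_0$. A *strong solution* is one with $w(t)\in V_S$, and with $Y\in L^\infty$ and $D\in L^2$ on bounded time intervals.

*Compatible data* are the initial values of the time derivatives,
$$\mathbf d=(v_0,v_1,v_2;\,q_0,q_1;\,w_0,\dots,w_3)\in (H^3\times H^2\times L^2)\times(H^2\times H^1)\times(H^3\times H^2\times H^1\times L^2),$$
such that $w_0\in V_S$ and (1.2)–(1.3) and their first time derivative hold at $t=0$. In these conditions $\xi,\xi_t,\xi_{tt}$ take the values $Ew_0,Ev_0,Ev_1$. We write $|\mathbf d|$ for the sum of the norms, and $U_j=(v_j,w_{j+1})$. A solution *has data* $\mathbf d$ if $(w,U,U_t)(0)=(w_0,U_0,U_1)$.

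Every smooth solution has compatible data. Other examples are given by a fluid at rest and arbitrary $w_0,w_1\in C_c^\infty(S)^3$.

### 1.2 Previous results

Local existence goes back to Coutand and Shkoller [CS]; see also [BGT]. The best global results for small data are the following.

* Ignatova, Kukavica, Lasiecka and Tuffaha [IKLT] treat the wave equation with $\alpha>0$ and an additional stabilizing term proportional to $w$.
* Kukavica and Ożański [KO1] remove that term for the flat channel $S=\mathbb T^2\times(0,1)$, $F=\mathbb T^2\times(1,2)$, with $\alpha>0$ and constants depending on $\alpha$. In [KO2] they treat a flat layer between two fluid layers.
* Coutand [C] treats the wave equation with $\alpha=0$ in the flat channel, allowing gravity. He proves convergence to a solution with flat interface.
* Ingimarson, Kukavica and Ożański [IKO] treat curved domains with $\alpha>0$ when the fluid contains a vacuum bubble, which controls the mean pressure. They state that the problem in a general domain remains open.
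* Disser and Luckas [DL] treat the undamped Lamé system in curved domains for a simplified model in which the interface does not move. They prove convergence to pressure waves, extending the linear theory of Avalos and Triggiani [AT].

### 1.3 New results

**Theorem 1.** *Fix $\alpha_0>0$. There are $\varepsilon_0,\sigma,C>0$, depending only on $F,S,\nu,\mathsf C,\alpha_0$, with the following property. Let $0\le\alpha\le\alpha_0$. Let $\mathbf d$ be compatible, with $|\mathbf d|\le\varepsilon_0$ and*
$$\int_FJ\big|_{t=0}=|F|.\tag{1.4}$$
*Then (1.2)–(1.3) has a unique strong solution on $[0,\infty)$ with data $\mathbf d$, and*
$$\sup_{t\ge0}\,(Y+|c|)+\|D\|_{L^2(0,\infty)}+\|w-c\|_{L^2(0,\infty;H^{1/2}(\Gamma))}\le C|\mathbf d|.\tag{1.5}$$
*The limit $c_\infty=\lim_{t\to\infty}c(t)$ exists, and $\|v(t)\|_s+\|w(t)-c_\infty\|_{H^{s-1/2}(\Gamma)}\to0$ for $1\le s<3$. Moreover,*
$$Y(t)+|c(t)-c_\infty|\le C|\mathbf d|\,\mathrm e^{-\sigma\alpha t}\quad\text{for a.e. }t\ge0.\tag{1.6}$$

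Condition (1.4) says that the fluid has its reference volume. It is automatic when $w_0|_\Gamma=0$, as in [KO1]. In the clamped case it is not used for global existence or for the bounds on $Y$ and $D$ in (1.5).

A *pressure mode* of frequency $\omega>0$ is a field $\phi\in H^1_0(S)^3$ such that, for some $p\in\mathbb R$,
$$e(\phi,\varphi)-\omega^2(\phi,\varphi)=p\int_S\operatorname{div}\varphi\qquad\text{for all }\varphi\in V_S.\tag{1.7}$$
Thus $\phi$ is a Dirichlet eigenfunction whose traction on $\Gamma$ is a constant multiple of the normal. Choosing an $L^2$-orthonormal basis of the pressure modes at each frequency gives a possibly empty family $(\phi_k,\omega_k,p_k)$. A *pressure wave* is a finite-energy sum
$$W=\sum_k(A_k\cos\omega_kt+B_k\sin\omega_kt)\phi_k .$$

**Theorem 2.** *If $\alpha=0$ in Theorem 1, there is a pressure wave $W$ such that*
$$\|w(t)-c_\infty-W(t)\|_1+\|w_t(t)-W_t(t)\|_0\to0 .$$
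*In particular, if there is no nonzero pressure mode, the whole system comes to rest.*

Theorem 1 removes both the flatness and the damping assumed in [KO1]. Its case $\alpha>0$ already solves the problem left open in [IKO]. Its case $\alpha=0$, with Theorem 2, goes beyond [C] by allowing curved interfaces, the Lamé system, and floating bodies. We do not treat gravity, a disconnected fluid, or a floating Lamé body, for which (1.1) fails.

The order of the rate in (1.6) is optimal. In the flat channel with $\mathsf C=\mathrm{Id}$, take
$$v=0,\qquad w=\varepsilon\operatorname{Re}(\mathrm e^{\lambda t})\sin(\pi x_3)e_3,\qquad q=-\partial_3w_3|_\Gamma,\qquad\lambda^2+\alpha\lambda+\pi^2=0 .$$
This is an exact solution, and $\operatorname{Re}\lambda=-\alpha/2$ for $\alpha<2\pi$.

**Method.** The proofs in [KO1, C, IKO] use energy estimates for tangential derivatives. In a curved undamped solid these produce commutators that nothing dissipates. We use energy estimates only for time derivatives, so that every error term contains two dissipated factors.

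At a fixed time, time derivatives do not control spatial derivatives (see [R, §3.2]). We recover spatial regularity by writing the interface conditions as an ordinary differential equation that is exponentially stable in Sobolev spaces on $\Gamma$ (Lemma 4). A separate argument bounds the drift of a floating body (Section 6).

Constants implied by $\lesssim$ depend neither on $\alpha\in[0,\alpha_0]$ nor on the time interval.

## 2. An energy estimate in a prescribed geometry

In Sections 2–4, $I=(s,T)$ is a bounded interval and $\xi$ is a given field on $I\times F$. We assume that
$$\delta:=\|\xi\|_{L^\infty H^3}+\|\xi_t\|_{L^\infty H^3}+\|\xi_{tt}\|_{L^\infty H^2}+\sum_{j=1}^3\|\partial_t^j\xi\|_{L^2H^1}$$
is sufficiently small. Let $K$ stand for $J$, $A$, or a coefficient of $a_\xi$. Each is a smooth function of $\nabla\xi$. Since $H^2$ is an algebra that multiplies $H^1$ and $L^2$, the chain rule gives
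$$\|K-K|_{\xi=0}\|_{L^\infty H^2}+\|K_t\|_{L^\infty H^2}+\|K_{tt}\|_{L^\infty H^1}+\sum_{j=1}^3\|\partial_t^jK\|_{L^2L^2}\lesssim\delta.\tag{2.1}$$
The form $a_\xi$ is symmetric. By the Poincaré and Korn inequalities, $a_\xi(\varphi,\varphi)\gtrsim\|\varphi\|_{H^1(F)}^2$ on $V$. Let $\rho=J$ on $F$ and $\rho=1$ on $S$.

**A right inverse of the divergence.** Bogovskiĭ's operator $\mathfrak B$ is a right inverse of $\operatorname{div}$, bounded from mean-zero $L^p(F)$ to $W^{1,p}_0(F)^3$ for $1<p<\infty$ [G, §III.3]. Extend its values by zero to $S$. Fix $\zeta\in C_c^\infty(\Omega)^3$ with $\int_F\operatorname{div}\zeta=1$, and put
$$Rg=\mathfrak B\Big(g-\operatorname{div}\zeta\int_Fg\Big)+\zeta\int_Fg,\qquad R_\xi=R(\operatorname{div}_\xi R)^{-1}.$$
For $p\in\{3/2,2\}$ we have $\operatorname{div}_\xi R=\mathbb I+O(\delta)$ on $L^p(F)$. So $R_\xi:L^p(F)\to W_0^{1,p}(\Omega)^3$ is a bounded right inverse of $\operatorname{div}_\xi$.

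The Piola identity gives $\int_F\operatorname{div}_\xi\varphi=0$ for $\varphi\in W_0^{1,p}(F)^3$. Hence $r=R_\xi g$ satisfies
$$r|_S=\mu\zeta,\qquad\mu=\frac{\int_Fg}{\int_F\operatorname{div}_\xi\zeta},\qquad\text{and}\qquad r_t=R_\xi(g_t-A_t:\nabla r).\tag{2.2}$$

Consider the system
$$\mathcal L_\xi(z,\pi,y)=G,\qquad\operatorname{div}_\xi z=g,\qquad Z=(z,y_t)\in V,\tag{2.3}$$
where $G[\varphi]$ depends only on $\varphi|_F$. Let $\|G\|_*$ be its norm in the dual of $H^1(F)^3$. Test with $R_\xi(\pi-\langle\pi\rangle)$, which vanishes on $S$, and with $R_\xi\pi$. This gives
$$\begin{aligned}\|\pi-\langle\pi\rangle\|_0&\lesssim\|z_t\|_0+\|z\|_1+\|G\|_*,\\ \|\pi\|_0&\lesssim\|Z_t\|_0+\|z\|_1+\|y_t\|_0+\|\nabla y\|_0+\|G\|_*.\end{aligned}\tag{2.4}$$

**Lemma 3.** *Let (2.3) hold with $Z\in L^2V\cap H^1L^2$, $y\in H^1V_S$ and $\pi\in L^2L^2$. Then*
$$\sup_I(\|Z\|_0+\|\nabla y\|_0)+\|z\|_{L^2H^1}+\sqrt\alpha\,\|y_t\|_{L^2L^2}\lesssim\|Z(s)\|_0+\|\nabla y(s)\|_0+\big\|\,\|G\|_*\big\|_{L^2}+[g],$$
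*where $[g]=\|g\|_{L^\infty L^2}+\|g\|_{L^2L^2}+\|g_t\|_{L^2L^{3/2}}+\|g\|_{L^1L^1}+\|g_t\|_{L^1L^1}$.*

*Proof.* Test with $Z-r$, where $r=R_\xi g$. The pressure drops out, and
$$\begin{aligned}&\frac{d}{dt}\Big[\tfrac12(\rho Z,Z)+\tfrac12e(y,y)-(\rho Z,r)\Big]+a_\xi(z,z)+\alpha\|y_t\|_0^2\\&\quad=G[z-r]+\tfrac12(J_tz,z)_F+a_\xi(z,r)-(z,(Jr)_t)_F+(\alpha\mu-\mu_t)(y_t,\zeta)_S+\mu\,e(y,\zeta).\end{aligned}$$
By (2.1), (2.2) and the embedding $W^{1,3/2}\subset L^2$,
$$\|r\|_{L^\infty H^1}+\|r\|_{L^2H^1}+\|r_t\|_{L^2L^2}+\|\mu\|_{L^1}+\|\mu_t\|_{L^1}\lesssim[g].$$
For $\mu_t$ we used $\|A_t:\nabla r\|_{L^1L^1}\le\|A_t\|_{L^2L^2}\|\nabla r\|_{L^2L^2}$.

The time integral of the last two terms of the identity is therefore $O\big([g]\sup(\|Z\|_0+\|\nabla y\|_0)\big)$. The term with $J_t$ is $O(\delta\|z\|_0^2)$ and is absorbed. The Cauchy–Schwarz and Young inequalities handle the rest. ∎

## 3. Relaxation of the interface

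For $k=1,2,3$ let $\mathcal X_k$ be the space of
$$X=(z,\pi,y)\in H^k(F)^3\times H^{k-1}(F)\times H^k(S)^3$$
with $z|_{\Gamma_F}=0$ and $y|_{\Gamma_S}=0$. Let $\mathcal Y_1=V'\times L^2(F)$. For $k=2,3$ let $\mathcal Y_k$ consist of the pairs $(\ell,g)$ with $g\in H^{k-1}(F)$ and
$$\ell[\varphi]=(h_F,\varphi)_F+(h_S,\varphi)_S+(\mathsf M,\nabla\varphi)_F,\qquad h_F,h_S\in H^{k-2},\quad\mathsf M\in H^{k-1},$$
with the quotient norm. Consider the problem without inertia:
$$\begin{gathered}a_\xi(z,\varphi)-(\pi,\operatorname{div}_\xi\varphi)_F+e(y,\varphi)+(y,\varphi)_S=\ell[\varphi]\qquad(\varphi\in V),\\ \operatorname{div}_\xi z+\langle\pi\rangle=g,\qquad y(t)|_\Gamma=b_0+\int_s^tz|_\Gamma .\end{gathered}\tag{3.1}$$
The lower-order terms $(y,\varphi)_S$ and $\langle\pi\rangle$ are inserted to remove kernels.

**Lemma 4.** *There is $\sigma_0>0$ with the following property. Let $k\in\{2,3\}$, and let $X\in L^\infty\mathcal X_1$ solve (3.1) with $b_0\in H^{k-1/2}(\Gamma)$ and $(\ell,g)\in L^\infty\mathcal Y_k$. Then $X\in L^\infty\mathcal X_k$, and for a.e. $t\in I$*
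$$\|X(t)\|_{\mathcal X_k}\lesssim\mathrm e^{-\sigma_0(t-s)}\|b_0\|_{H^{k-1/2}}+\|(\ell,g)\|_{L^\infty\mathcal Y_k}+\delta\|X\|_{L^\infty\mathcal X_k}.$$

*Proof.* In Steps 1–3 we take $\xi=0$ and $k\in\{1,2,3\}$.

*Step 1: reduction to $\Gamma$.* Prescribe $z|_\Gamma$ and $y|_\Gamma$, and use only test functions vanishing on $\Gamma$. This gives two separate Dirichlet problems.

In the fluid, integrating the constraint determines $\langle\pi\rangle$. What remains is the usual Stokes problem for $(z,\pi-\langle\pi\rangle)$, with its flux condition satisfied. In the solid we have a coercive elliptic system. By the classical theory ([G, Ch. IV], [M, Ch. 4]), both are uniquely solvable, and
$$\|X\|_{\mathcal X_k}\lesssim\|(\ell,g)\|_{\mathcal Y_k}+\|z\|_{H^{k-1/2}(\Gamma)}+\|y\|_{H^{k-1/2}(\Gamma)}.\tag{3.2}$$

Using the solutions with $(\ell,g)=0$ and boundary value $d$, define
$$\langle\Lambda_Fd,\varphi|_\Gamma\rangle=a_0(z,\varphi)-(\pi,\operatorname{div}\varphi)_F,\qquad\langle\Lambda_Sd,\varphi|_\Gamma\rangle=e(y,\varphi)+(y,\varphi)_S .$$
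These traction operators are bounded from $H^{k-1/2}(\Gamma)$ to $H^{k-3/2}(\Gamma)$. Both are symmetric and coercive on $H^{1/2}(\Gamma)$. For $\Lambda_F$ this follows from
$$\langle\Lambda_Fd,d'\rangle=a_0(z,z')+|F|\langle\pi\rangle\langle\pi'\rangle .$$
Subtract the solutions with data $(\ell,g)$ and zero boundary values. Then (3.1) is equivalent to the following equation for $b=y|_\Gamma$:
$$\Lambda_Fb_t+\Lambda_Sb=h,\qquad b(s)=b_0,\qquad\|h\|_{H^{k-3/2}}\lesssim\|(\ell,g)\|_{\mathcal Y_k}.\tag{3.3}$$

*Step 2: invertibility.* Let $\Lambda$ be either $\Lambda_F$, or $\lambda\Lambda_F+\Lambda_S$ with $\operatorname{Re}\lambda\ge0$. We claim that $\Lambda:H^{k-1/2}\to H^{k-3/2}$ is an isomorphism of the complexified spaces. For $k=1$ this is the Lax–Milgram lemma.

Assume the claim for some $k\le2$. We use Nirenberg's translation argument. Let $\Psi_\tau$ be the flow of a smooth vector field that is tangent to $\Gamma$ and compactly supported in $\Omega$. Composition with $\Psi_\tau$ preserves $F$, $S$ and $\Gamma$. It changes the coefficients of the two Dirichlet problems, and of their tractions, by $O(\tau)$ in every $C^m$ norm. So (3.2) gives
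$$\|\Lambda(d\circ\Psi_\tau)-(\Lambda d)\circ\Psi_\tau\|_{H^{k-3/2}}\le C_\Lambda|\tau|\,\|d\|_{H^{k-1/2}} .$$
Suppose $d\in H^{k-1/2}$ and $\Lambda d\in H^{k-1/2}$. Then $\Lambda(d\circ\Psi_\tau-d)=O(\tau)$ in $H^{k-3/2}$, and so $d\circ\Psi_\tau-d=O(\tau)$ in $H^{k-1/2}$. Every tangential derivative of $d$ therefore lies in $H^{k-1/2}$. This proves the claim for $k+1$.

*Step 3: stability.* By Step 2, $\mathcal T=\Lambda_F^{-1}\Lambda_S$ is bounded on $H^{k-1/2}(\Gamma)$, and $\lambda+\mathcal T$ is invertible for $\operatorname{Re}\lambda\ge0$. The spectrum of $\mathcal T$ is thus a compact subset of the open right half-plane. Hence $\|\mathrm e^{-t\mathcal T}\|\lesssim\mathrm e^{-\sigma_0t}$ for some $\sigma_0>0$.

Equation (3.3) reads $b_t=-\mathcal Tb+\Lambda_F^{-1}h$. Duhamel's formula bounds $b$ in $H^{k-1/2}$, and the equation then bounds $b_t=z|_\Gamma$ in the same space. With (3.2), this gives existence, uniqueness and the stated estimate for $\xi=0$ and $k=1,2,3$.

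*Step 4: small $\xi$.* Move the terms containing $a_\xi-a_0$ and $\operatorname{div}_\xi-\operatorname{div}$ to the right side. By (2.1) they define an operator $\mathcal X_k\to\mathcal Y_k$ of norm $O(\delta)$ for $k=1,2,3$. So (3.1) is the fixed point equation of a map that is a contraction on both $L^\infty\mathcal X_1$ and $L^\infty\mathcal X_k$. The two fixed points coincide, and Step 3 gives the estimate. ∎

## 4. The linear estimate

Define
$$\mathcal E=\sum_{j=0}^2\big(\|\partial_t^jU\|_0+\|\nabla\partial_t^jw\|_0\big)+\|v\|_1+\|v_t\|_1\lesssim Y,$$
$$Q(I)=\sup_I\mathcal E+\|D\|_{L^2(I)},\qquad N(I)=\sup_IY+\|D\|_{L^2(I)},$$
$$\|f\|_{\mathcal F}=\|f\|_{L^\infty H^1}+\|f_t\|_{L^\infty L^2}+\sum_{j=0}^2\|\partial_t^jf\|_{L^2L^2}.$$

**Proposition 5.** *Let $(v,q,w)$ solve the linear problem (1.2) on $I=(s,T)$, with $\xi$ and $f$ given. Assume $Q(I)+\|f\|_{\mathcal F}<\infty$, $w(s)\in H^3\cap V_S$ and $w_t(s)\in H^2$. Then $N=N(I)$ is finite, and for a.e. $t\in I$*
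$$Y(t)\lesssim\mathrm e^{-\sigma_0(t-s)}\big(\|\nabla w(s)\|_2+\|w_t(s)\|_2\big)+Q(I)+\operatorname{osc}_Ic+\|f\|_{\mathcal F}+\delta N,\tag{4.1}$$
$$Q(t,T)+\sqrt\alpha\sum_{j=1}^3\|\partial_t^jw\|_{L^2(t,T;L^2)}\lesssim\mathcal E(t)+\|f\|_{\mathcal F}+\delta N.\tag{4.2}$$

*Proof of (4.1).* Replacing $w$ by $w-c(s)$ does not affect the linear problem. So we may assume $\|w\|_0\lesssim Q(I)+\operatorname{osc}_Ic$.

Testing (1.2) with $R_\xi g$ for fixed $g\in L^2(F)$ shows that $q\in W^{1,\infty}L^2$. We may therefore differentiate once:
$$\mathcal L_\xi(v_t,q_t,w_t)=G_1,\qquad\operatorname{div}_\xi v_t=g_1:=-A_t:\nabla v,\tag{4.3}$$
$$G_1[\varphi]=(f_t-J_tv_t,\varphi)_F-(\partial_ta_\xi)(v,\varphi)+(qA_t,\nabla\varphi)_F .$$
By (2.4), $\|q\|_0+\|q_t\|_0\lesssim Q(I)+\|f\|_{\mathcal F}$.

Apply Lemma 4 with $k=3$ to $(v,q,w)$, with
$$\ell=(f-Jv_t,\cdot)_F+(w-w_{tt}-\alpha w_t,\cdot)_S,\qquad g=\langle q\rangle .$$
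These data are $O(Q(I)+\operatorname{osc}_Ic+\|f\|_{\mathcal F})$ in $\mathcal Y_3$.

Next apply it with $k=2$ to $(v_t,q_t,w_t)$, with
$$\ell=G_1-(Jv_{tt},\cdot)_F+(w_t-w_{ttt}-\alpha w_{tt},\cdot)_S,\qquad g=g_1+\langle q_t\rangle .$$
These data are $O\big(Q(I)+\|f\|_{\mathcal F}+\delta(\|v\|_2+\|q\|_1)\big)$ in $\mathcal Y_2$, which is bounded by the first application. This proves $N<\infty$ and (4.1).

*Proof of (4.2).* We first list the product estimates. The functions $\nabla v$, $v_t$ and $q$ are $O(N)$ in $L^\infty_{t,x}$, and $K_t$ is $O(\delta)$ there. By (2.1), the products
$$K_t\nabla v,\quad K_t\nabla v_t,\quad K_tv_t,\quad K_tv_{tt},\quad K_tq,\quad K_{tt}\nabla v,\quad K_{tt}v_t,\quad K_{tt}q\tag{4.4}$$
are $O(\delta N)$ in $L^2L^2$. In particular $\big\|\,\|G_1\|_*\big\|_{L^2}\lesssim\|f\|_{\mathcal F}+\delta N$.

Applying (2.4) to (4.3) now gives $\|q_t-\langle q_t\rangle\|_{L^2L^2}\lesssim N+\|f\|_{\mathcal F}$. Hence
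$$\|q_tA_t\|_{L^2L^2}\le\|\langle q_t\rangle\|_{L^\infty}\|A_t\|_{L^2L^2}+\|q_t-\langle q_t\rangle\|_{L^2L^2}\|A_t\|_{L^\infty_{t,x}}\lesssim\delta(N+\|f\|_{\mathcal F}).\tag{4.5}$$
The mean pressure, which need not decay, is used only in $L^\infty_t$.

Now consider $\partial_t^iA:\nabla\partial_t^jv$ with $i\ge1$ and $i+j\le3$. It is $O(\delta N)$ in each of the following spaces.

* In $L^1L^1$, because both factors are in $L^2L^2$.
* In $L^2L^{3/2}$, because $\partial_t^iA\in L^\infty L^6$ if $i\le2$, and $\nabla v\in L^\infty_{t,x}$ if $i=3$.
* In $L^\infty L^2\cap L^2L^2$ when $i+j\le2$, because one factor is then $A_t$ or $\nabla v$.

Consequently
$$[g_1]+[\partial_tg_1]+[A_t:\nabla v_t]\lesssim\delta N.\tag{4.6}$$

Apply Lemma 3 on $(t,T)$ to (1.2) and to (4.3). Apply it also on $(t,T-h)$ to the forward difference quotient $\Delta_h(v_t,q_t,w_t)$. This solves (2.3) with
$$G=\Delta_hG_1-(\Delta_h\mathcal L_\xi)\big((v_t,q_t,w_t)(\cdot+h)\big),\qquad g=\Delta_hg_1-\Delta_hA:\nabla v_t(\cdot+h),$$
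where $\Delta_h\mathcal L_\xi$ is obtained by differencing the coefficients.

A difference quotient is an average of translates of the derivative. So the estimates (4.4)–(4.6) apply uniformly in $h$, and bound these sources by $C(\|f\|_{\mathcal F}+\delta N)$. Let $h\to0$ at a Lebesgue point $t$ of $(U_{tt},\nabla w_{tt})$.

This controls all terms in (4.2) except $\sup(\|v\|_1+\|v_t\|_1)$. For that term use $\frac d{dt}(\|v\|_1^2+\|v_t\|_1^2)\lesssim D^2$. ∎

## 5. Local existence and uniqueness

**Proposition 6.** *There is $M$ such that, for sufficiently small compatible data, (1.2)–(1.3) has a strong solution on $[0,1]$ with $N(0,1)+\sup|c|\le M|\mathbf d|$. A strong solution with $N+\sup|c|$ sufficiently small is unique among all strong solutions with the same data.*

*Proof. Step 1: the linear problem with regular coefficients.* Let $\xi$ and $f$ be given on $(0,1)$, with $\delta$ small and $\|f\|_{\mathcal F}<\infty$. Assume that $\xi,\xi_t,f,f_t$ have the initial values prescribed by $\mathbf d$. We construct a solution of (1.2) with data $\mathbf d$ and
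$$N(0,1)\lesssim|\mathbf d|+\|f\|_{\mathcal F}.\tag{5.1}$$

Assume first that $\xi\in H^3(0,1;H^3(F))$. Constants $C'$ may depend on this norm and on $f$, but not on the Galerkin index $n$.

Let $V_\xi=\{\varphi\in V:\operatorname{div}_\xi\varphi=0\}$ and $P(t)=\mathbb I-R_\xi\operatorname{div}_\xi$. Since $PR=0$, the map $P:V_0\to V_\xi$ is an isomorphism with inverse $\mathbb I-R\operatorname{div}$. It is of class $H^3$ in time. Its time derivatives depend only on $\varphi|_F$ and take values in the range of $R$.

Choose increasing finite-dimensional spaces $V^n\subset V_0$ with dense union, each containing $\psi_j=(\mathbb I-R\operatorname{div})U_j$ for $j=0,1$. We seek $U=P\psi$ and $w=w_0+\int_0^tU|_S$, with $\psi(t)\in V^n$ and $\psi(0)=\psi_0$, such that
$$\mathcal R[P\varphi]=0\quad(\varphi\in V^n),\qquad\text{where }\mathcal R=\mathcal L_\xi(v,0,w)-(f,\cdot)_F .\tag{5.2}$$
This is a linear Volterra integro-differential system with invertible mass matrix. It has a solution $\psi\in H^3(0,1;V^n)$.

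Write a superscript $(j)$ for $\partial_t^j$, and put
$$r_j=U^{(j)}-P\psi^{(j)}=\sum_{i<j}\tbinom jiP^{(j-i)}\psi^{(i)} .$$
These fields lie in the range of $R$. Differentiating $\operatorname{div}_\xi v=0$ therefore gives
$$r_0=0,\qquad r_1=-R_\xi(A_t:\nabla v),\qquad r_2=-R_\xi(2A_t:\nabla v_t+A_{tt}:\nabla v).$$

*Initial values.* We have $U(0)=U_0$. By compatibility, $U_1=P\psi_1+r_1(0)$, and $U_1$ satisfies (5.2) at $t=0$ in place of $U_t(0)$. So $U_t(0)-U_1$ belongs to $PV^n$ and is $\rho$-orthogonal to it. Hence $U_t(0)=U_1$, and $\|r_j(0)\|_1\lesssim|\mathbf d|$.

Likewise $U_2$ satisfies the time derivative of (5.2) at $t=0$, so $U_{tt}(0)-U_2$ is $\rho$-orthogonal to $PV^n$. Since $U_{tt}(0)-r_2(0)\in PV^n$, we get $\|U_{tt}(0)\|_0\lesssim|\mathbf d|$. Thus $\mathcal E(0)\lesssim|\mathbf d|$.

*Bounds.* Differentiate (5.2) $j\le2$ times and take $\varphi=\psi^{(j)}$:
$$\mathcal R^{(j)}[U^{(j)}-r_j]=-\sum_{i<j}\tbinom ji\mathcal R^{(i)}[P^{(j-i)}\psi^{(j)}].$$
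We have $\|\psi^{(j)}\|_{H^1(F)}\lesssim\|v^{(j)}\|_1$ and $\|\mathcal R\|_{V'}+\|\mathcal R^{(1)}\|_{V'}\le C'(\mathcal E+1)$. So the right side is at most $C'(\mathcal E+1)D$. Also
$$\|r_j\|_1\le C'(\|v\|_1+\|v_t\|_1),\qquad\|\partial_tr_j\|_1\le C'D+k_2(t)\mathcal E,\qquad k_2\in L^2(0,1).$$
The terms of $\mathcal R^{(j)}[\varphi]$ that contain $f$ or a differentiated coefficient are at most $(C'\mathcal E+\|f^{(j)}\|_0)\|\varphi\|_{H^1(F)}$. As in Lemma 3, it follows that
$$H=\sum_{j=0}^2\Big[\tfrac12(\rho U^{(j)},U^{(j)})+\tfrac12e(w^{(j)},w^{(j)})-(\rho U^{(j)},r_j)\Big]$$
satisfies $H_t+c_0D^2\le k_1(t)(\mathcal E^2+1)$. Here $c_0>0$ and $k_1\in L^1(0,1)$ are independent of $n$.

Add to $H$ a large multiple of $\|v\|_1^2+\|v_t\|_1^2$, whose derivative is $O(\mathcal ED)$. The sum is comparable to $\mathcal E^2$. Gronwall's inequality bounds $Q(0,1)$ uniformly in $n$.

Consequently $v$, $v_t$ and $r_j$ are equicontinuous in $H^1$, and $H(t)\le H(0)+o(1)$ as $t\to0$, uniformly in $n$. Therefore
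$$\mathcal E(t)\lesssim|\mathbf d|+o(1)\qquad(t\to0),\tag{5.3}$$
with an implied constant independent of the extra regularity of $\xi$.

A weak-$*$ limit has data $\mathbf d$, satisfies (5.3), and has $\mathcal R=0$ on $V_\xi$. Defining $q$ by $(q,g)=\mathcal R[R_\xi g]$ gives a solution of (1.2). On a unit interval $\operatorname{osc}c\lesssim Q$. So Proposition 5 and (5.3) give (5.1), after absorbing $\delta N$.

*Step 2: general $\xi$.* Let $\mathsf S_\epsilon$ be extension, spatial mollification and restriction to $F$. Apply Step 1 to
$$\xi^\epsilon=\xi(0)+t\xi_t(0)+\mathsf S_\epsilon\big(\xi-\xi(0)-t\xi_t(0)\big)\in H^3(0,1;H^3(F)).$$
The initial values of $\xi$ and $\xi_t$ are unchanged, $\delta$ increases at most by a fixed factor, and $\nabla\xi^\epsilon\to\nabla\xi$ uniformly. By (5.1) we can pass to the limit. The solution of the linear problem is unique by Lemma 3 and (2.4).

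*Step 3: contraction.* Let $\mathcal K$ be the set of $\tilde v$ with $\tilde v(0)=v_0$, $\tilde v_t(0)=v_1$ and
$$\|\tilde v\|_{L^\infty H^3}+\|\tilde v_t\|_{L^\infty H^2}+\|\tilde v_{tt}\|_{L^2H^1}\le M|\mathbf d| .$$
It is complete in the metric of $L^2H^1$. For large $M$ it contains $v_0+t\,\mathrm e^{-t\sqrt{1-\Delta}}\bar v_1$, where $\bar v_1$ is an $H^2$ extension of $v_1$.

Given $\tilde v\in\mathcal K$, put $\xi=Ew_0+\int_0^tE\tilde v$ and $f=-\nabla\tilde v\,\mathbf b$, where $\mathbf b=A^T(\tilde v-\xi_t)$. Then $\delta\lesssim M|\mathbf d|$. The fields $\nabla\tilde v$, $\mathbf b$ and $\mathbf b_t$ are $O(M|\mathbf d|)$ in $L^\infty H^2$. For $j\le2$, the fields $\partial_t^j\nabla\tilde v$ and $\partial_t^j\mathbf b$ are $O(M|\mathbf d|)$ in $L^2L^2$. The product rule gives
$$\|f\|_{\mathcal F}\lesssim(M|\mathbf d|)^2.\tag{5.4}$$
By (5.1), the map $\tilde v\mapsto v$ preserves $\mathcal K$ if $M$ is large and then $|\mathbf d|$ is small.

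Take $\tilde v^1,\tilde v^2\in\mathcal K$, and let $d=\|\tilde v^1-\tilde v^2\|_{L^2(0,\tau;H^1)}$ with $\tau\le1$. On $(0,\tau)$,
$$\|K^1-K^2\|_{L^\infty L^2}\lesssim\tau^{1/2}d,\qquad\|(A^1-A^2)_t\|_{L^2L^2}\lesssim d,\qquad\|f^1-f^2\|_{L^2L^2}\lesssim d\max_i\|\tilde v^i\|_{L^\infty W^{1,\infty}} .$$
The difference of the two solutions has zero initial values. It solves (2.3) in the geometry $\xi^1$, with
$$G=(f^1-f^2,\cdot)_F-(\mathcal L_{\xi^1}-\mathcal L_{\xi^2})(v^2,q^2,w^2),\qquad g=-(A^1-A^2):\nabla v^2 .$$
Use $v^2_t,\nabla v^2,q^2\in L^\infty_{t,x}$ and $\nabla v^2_t\in L^\infty L^6$. With $N_2$ the norm $N$ of the second solution, Lemma 3 gives
$$\|v^1-v^2\|_{L^2(0,\tau;H^1)}\lesssim\Big(\tau^{1/2}N_2+\|(\tilde v^1,\tilde v^2,v^2)\|_{L^\infty(0,\tau;W^{1,\infty})}\Big)d.\tag{5.5}$$
With $\tau=1$, the map is a contraction. Its fixed point solves (1.2)–(1.3).

*Step 4: uniqueness.* Let the first solution be small and the second be any strong solution. Suppose they agree up to a time $t_0$. Both $v^2$ and $\xi^2$ are continuous in $W^{1,\infty}$, so they are small in that norm on a short interval $(t_0,t_0+\tau)$. There (5.5) holds with $\tilde v^i=v^i$, and it gives $d=0$ for small $\tau$. By Lemma 3 and (2.4) the solutions agree on this interval. ∎

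## 6. The interface displacement and the drift

In this section $(v,q,w)$ is a strong solution of (1.2)–(1.3) on $[0,T]$ satisfying (1.4). We assume
$$N(0,T)+\sup|c|\le\varepsilon\tag{6.1}$$
with $\varepsilon$ small. Since $\xi_t=E(v|_\Gamma)$, the computation leading to (5.4) gives, on every $I\subset(0,T)$,
$$\delta\lesssim\varepsilon,\qquad\|f\|_{\mathcal F}\lesssim N(I)^2\le\varepsilon N(I).\tag{6.2}$$
Put
$$\beta=(w-c)|_\Gamma,\qquad B=\|\beta\|_{H^{1/2}(\Gamma)},\qquad m=\int_S\operatorname{div}w .$$
In the floating case put also $\theta=\int_S(w-c)$.

The field $\xi$ is Lipschitz on $\Omega$ and vanishes on $\partial\Omega$. Hence $\int_\Omega(J-1)=0$, and the Piola identity gives
$$\int_F\operatorname{div}_\xi\varphi=-\int_SA:\nabla\varphi\qquad(\varphi\in V).\tag{6.3}$$
Since $v-\xi_t\in H_0^1(F)^3$, we have $\frac d{dt}\int_FJ=\int_F\operatorname{div}_\xi\xi_t=\int_F\operatorname{div}_\xi v=0$. With (1.4) this gives $\int_S(J-1)=0$.

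In $S$ we have $\nabla\xi=\nabla E\beta$ and $J-1=\operatorname{div}\xi+O(|\nabla\xi|^2)$. Since $m=\int_S\operatorname{div}\xi$,
$$|m|\lesssim B^2.\tag{6.4}$$

Let $\varphi\in V_S$ satisfy $\int_S\operatorname{div}\varphi=0$, and extend it to $F$ by $E$. By (6.3), $|\int_F\operatorname{div}_\xi\varphi|\lesssim B\|\varphi\|_1$. Also $|\langle q\rangle|\lesssim\varepsilon$, and $\|q-\langle q\rangle\|_0\lesssim D$ by (2.4). So for such $\varphi$, (1.2) gives
$$|(w_{tt}+\alpha w_t,\varphi)_S+e(w,\varphi)|\lesssim(D+\varepsilon B)\|\varphi\|_1.\tag{6.5}$$

In the flat case, Coutand [C] found that horizontal derivatives of the interface displacement are square integrable in time. The next lemma is a counterpart in general geometry.

**Lemma 7.** *For $I\subset(0,T)$ we have $\|B\|_{L^2(I)}\lesssim N(I)$. In the floating case also $\|\theta\|_{L^2(I)}\lesssim N(I)$.*

*Proof.* Let $V^\circ$ consist of the $\varphi\in V_S$ with $\int_S\operatorname{div}\varphi=0$ and, in the floating case, $\int_\Gamma\varphi=0$. On $V^\circ$ we have $e(\varphi,\varphi)\gtrsim\|\varphi\|_1^2$. Fix $\chi\in V_S$ with $\int_S\operatorname{div}\chi=1$ and, in the floating case, $\int_\Gamma\chi=0$. Then $y=w-c-m\chi$ takes values in $V^\circ$.

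The first two time derivatives of $c$ and $m$ are boundary integrals of $v$ and $v_t$, so they are $O(D)$. By (6.4) and (6.5),
$$(y_{tt}+\alpha y_t,\varphi)_S+e(y,\varphi)=h[\varphi],\qquad\|h\|\lesssim D+\varepsilon B,$$
for all $\varphi\in V_S$ with $\int_S\operatorname{div}\varphi=0$.

Let a hat denote the Fourier transform in time after multiplication by $\mathbf 1_I$, and write $N=N(I)$. The endpoint values of $y$ and $y_t$ are $O(N)$ in $H^1$. Therefore
$$(i\alpha\tau-\tau^2)(\hat y,\varphi)_S+e(\hat y,\varphi)=\hat h[\varphi]+O\big((1+|\tau|)N\|\varphi\|_1\big).\tag{6.6}$$

Fix a small $\tau_0>0$. For $|\tau|\le\tau_0$, take $\varphi=\overline{\hat y}$ and real parts. This gives $\|\hat y\|_1\lesssim\|\hat h\|+N$.

For $|\tau|\ge\tau_0$, integration by parts gives
$$\|\hat y\|_{H^{1/2}(\Gamma)}\lesssim|\tau|^{-1}\big(\|\widehat{y_t}\|_{H^{1/2}(\Gamma)}+N\big),$$
and $\|y_t\|_{H^{1/2}(\Gamma)}\lesssim D$ because $w_t=v$ on $\Gamma$. In the floating case, constant $\varphi$ are allowed in (6.6). They give $|\int_S\hat y|\lesssim\|\hat h\|+N/|\tau|$ for $|\tau|\ge\tau_0$.

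By Plancherel's theorem, $\|y\|_{L^2H^{1/2}(\Gamma)}\lesssim N+\varepsilon\|B\|_{L^2}$. In the floating case the same bound holds for $\|\int_Sy\|_{L^2}$. Since $w-c=y+m\chi$ and $|m|\lesssim\varepsilon B$, absorbing $\varepsilon\|B\|_{L^2}$ finishes the proof. ∎

The dissipation gives only $c_t\in L^2$, which does not keep a floating body away from the wall. The next lemma does.

**Lemma 8.** *In the floating case there is an absolutely continuous $\Theta(t)\in\mathbb R^3$ with*
$$|(c+\Theta)_t|\lesssim D^2+B^2+|\theta|^2,\qquad|\Theta|\lesssim\|v\|_1+B+|\theta|+|\theta_t|\lesssim\mathcal E .$$
*Consequently $\operatorname{osc}_Ic\lesssim Q(I)+\varepsilon N(I)$.*

*Proof.* For small $\gamma\in\mathbb R^3$ and any $\mathbf k\in\mathbb R^3$, let $(\psi_{\mathbf k},\pi_{\mathbf k})$ be the steady Stokes flow around the body translated by $\gamma$ and moving with velocity $\mathbf k$. That is, $\psi_{\mathbf k}\in V$ equals $\mathbf k$ on $S$, $\operatorname{div}_{E\gamma}\psi_{\mathbf k}=0$, $\langle\pi_{\mathbf k}\rangle=0$, and
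$$\langle\Sigma_{\mathbf k},\varphi|_\Gamma\rangle:=a_{E\gamma}(\psi_{\mathbf k},\varphi)-(\pi_{\mathbf k},\operatorname{div}_{E\gamma}\varphi)_F\qquad(\varphi\in V)$$
depends only on $\varphi|_\Gamma$. The flux condition holds by (6.3). By perturbation of (3.2), the solution exists and depends smoothly on $\gamma$ in $H^3(F)\times H^2(F)\subset W^{1,\infty}\times L^\infty$.

The form $\langle\Sigma_{\mathbf k},\mathbf l\rangle=a_{E\gamma}(\psi_{\mathbf k},\psi_{\mathbf l})$ is positive definite on $\mathbb R^3$. Fix $i\in\{1,2,3\}$. There is a unique $\mathbf k=\mathbf k(\gamma)$ with
$$\langle\Sigma_{\mathbf k},\mathbf l\rangle+\alpha|S|\,\mathbf k\cdot\mathbf l=\mathbf l_i\qquad(\mathbf l\in\mathbb R^3),\tag{6.7}$$
and it is smooth in $\gamma$, uniformly in $\alpha$.

Set $\gamma=c(t)$ and drop the subscript $\mathbf k$. Then $\psi_t$, $\Sigma_t$, $\mathbf k_t$ and $\mathbf k_{tt}$ are $O(D)$. Since $\xi-Ec=E\beta$, the coefficients of the geometries $\xi$ and $Ec$ differ by $O(B)$ in $L^2$.

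Test (1.2) with $\psi$. We have $e(w,\psi)=0$, and $\int_F\operatorname{div}_\xi\psi=0$ by (6.3). The remaining terms are
$$\begin{aligned}(Jv_t-f,\psi)_F&=\tfrac d{dt}(Jv,\psi)_F+O(D^2),\\ (q,\operatorname{div}_\xi\psi)_F&=\big(q-\langle q\rangle,(\operatorname{div}_\xi-\operatorname{div}_{Ec})\psi\big)_F=O(DB),\\ a_\xi(v,\psi)&=\langle\Sigma,v|_\Gamma\rangle+O(DB)=\langle\Sigma,c_t\rangle+\tfrac d{dt}\langle\Sigma,\beta\rangle+O(DB),\\ (w_{tt}+\alpha w_t,\mathbf k)_S&=\alpha|S|\mathbf k\cdot c_t+\tfrac d{dt}\big[\mathbf k\cdot(|S|c_t+\theta_t+\alpha\theta)-\mathbf k_t\cdot\theta\big]+O(D^2+D|\theta|).\end{aligned}$$
In the third line we used $\operatorname{div}_{Ec}v=(\operatorname{div}_{Ec}-\operatorname{div}_\xi)v$ and $v|_\Gamma=c_t+\beta_t$.

By (6.7), $\langle\Sigma,c_t\rangle+\alpha|S|\mathbf k\cdot c_t=\partial_tc_i$. Let $\Theta_i$ be the sum of the expressions under $d/dt$. This proves the first assertion. The second follows by integration and Lemma 7. ∎

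## 7. Proof of Theorem 1

**Global existence.** Suppose the solution of Proposition 6 has been extended to $[0,T]$, $T\ge1$, and satisfies (6.1). Write $N=N(0,T)$. On $(0,1)$ we have $\mathcal E\lesssim|\mathbf d|$. Use (6.2), and apply in turn (4.2) with $t\to0$, Lemma 8, and (4.1):
$$Q(0,T)\lesssim|\mathbf d|+\varepsilon N,\qquad\sup|c|\lesssim|\mathbf d|+\varepsilon N,\qquad N\lesssim|\mathbf d|+\varepsilon N .$$
(In the clamped case $c=0$ and Lemma 8 is not needed.) For a fixed small $\varepsilon$ we obtain
$$N(0,T)+\sup|c|\le C_*|\mathbf d|,\tag{7.1}$$
with $C_*$ independent of $T$ and $\alpha$.

For a.e. $t_0\in(T-\frac12,T)$, the time derivatives of the solution at $t_0$ are compatible data of size $O(C_*|\mathbf d|)$. Proposition 6 continues the solution from $t_0$ to $t_0+1$. The functions $w$, $U$, $U_t$, and hence $q$, match at $t_0$, so the result is a strong solution.

The continued solution satisfies $N+\sup|c|\lesssim(1+M)C_*|\mathbf d|$. If $\varepsilon_0$ is small, it therefore satisfies (6.1), and hence (7.1) again. Iterating gives a global solution, which is unique by Proposition 6. Lemma 7 completes the proof of (1.5). The estimates of Sections 4 and 6 now hold on unbounded intervals as well.

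**Convergence.** We have $v\in H^1(0,\infty;H^1)$ and $\beta\in H^1(0,\infty;H^{1/2}(\Gamma))$, so both tend to zero. In the floating case $\theta\in L^2(0,\infty)$, and $\theta_t$, $\theta_{tt}$ are bounded. So $\theta\to0$ and $\theta_t\to0$, and thus $\Theta\to0$. By Lemmas 7 and 8, $(c+\Theta)_t$ is integrable, so $c$ converges. Interpolation with (1.5) gives the convergence for every $s<3$.

**Exponential decay.** For $\alpha=0$, (1.6) follows from (1.5). Let $\alpha>0$ and $N_s=N(s,\infty)$. By (4.2),
$$\sum_{j=1}^3\int_s^\infty\|\partial_t^jw\|_0^2\lesssim\alpha^{-1}N_s^2 .$$

Next we use equipartition of energy, as in [IKLT, KO1], but only inside the solid. For $j\le2$ let $y=\partial_t^jw$ and $\eta=\partial_t^j\xi|_S$. Then $y-\eta\in H^1_0(S)^3$, and $y$ solves the elastic equation in $H^{-1}(S)$. Hence
$$\frac d{dt}(y_t,y-\eta)+e(y,y)=(y_t,y_t-\eta_t)-\alpha(y_t,y-\eta)+e(y,\eta).$$
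Here $\|y-\eta\|_0\lesssim\|\nabla y\|_0+\|\nabla\eta\|_0$. Also $\|\nabla\eta\|_0+\|\eta_t\|_0\lesssim B+D$, which is $O(N_s)$ in $L^2(s,\infty)$ by Lemma 7. Integrating gives $\int_s^\infty\|\nabla y\|_0^2\lesssim\alpha^{-1}N_s^2$, and so
$$\int_s^\infty\mathcal E^2\lesssim\alpha^{-1}N_s^2 .$$

Given $L>0$, choose $s'\in(s,s+L)$ at which (4.2) holds and $\mathcal E(s')\lesssim(\alpha L)^{-1/2}N_s$. By (4.2) and Lemma 8,
$$Q(s',\infty)+\operatorname{osc}_{(s',\infty)}c\lesssim\big((\alpha L)^{-1/2}+\varepsilon\big)N_s .$$
Then (4.1) on $(s',\infty)$ gives
$$N_{s+2L}\lesssim\big(\mathrm e^{-\sigma_0L}+(\alpha L)^{-1/2}+\varepsilon\big)N_s .$$
Take $L=L_0/\alpha\ge L_0/\alpha_0$, with $L_0$ large and $\varepsilon$ small, both independent of $\alpha$. Then $N_{s+2L}\le\frac12N_s$ for all $s\ge0$. Therefore $N_t\lesssim|\mathbf d|\mathrm e^{-\sigma\alpha t}$ with $\sigma=(\log2)/(2L_0)$. Since $|c(t)-c_\infty|\lesssim N_t$ by Lemma 8, (1.6) follows. ∎

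## 8. Proof of Theorem 2

Let $\alpha=0$ and $y=w-c_\infty\in V_S$. By (1.5), the orbit $(y,y_t)$ is precompact in $H^1\times L^2$. Let $\mathcal P\subset H^1\times L^2$ be the closed span of the pairs $(\phi_k,0)$ and $(0,\phi_k)$.

*Every limit point lies in $\mathcal P$.* Let $t_n\to\infty$. By (1.5) and the Arzelà–Ascoli theorem, a subsequence of $y(t_n+\cdot)$ converges in $C^1_{\rm loc}(\mathbb R;H^1)$ to some $y^\infty$. By Theorem 1, $y^\infty(t)\in H^1_0(S)^3$.

The function $D+\varepsilon B$ in (6.5) lies in $L^2(0,\infty)$. Passing to the limit gives
$$(y^\infty_{tt},\varphi)+e(y^\infty,\varphi)=0\qquad\text{for all }\varphi\in V_S\text{ with }\int_S\operatorname{div}\varphi=0.\tag{8.1}$$
In particular $y^\infty$ solves the elastic equation with homogeneous Dirichlet conditions. So
$$y^\infty=\sum_\omega(\mathbf A_\omega\cos\omega t+\mathbf B_\omega\sin\omega t),$$
where $\mathbf A_\omega,\mathbf B_\omega$ lie in the Dirichlet eigenspace with eigenvalue $\omega^2$. The series converges in $H^1$, uniformly in $t$.

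Multiply (8.1) by $\cos\omega t$, average over $[0,T]$, and let $T\to\infty$. This shows that the functional $e(\mathbf A_\omega,\cdot)-\omega^2(\mathbf A_\omega,\cdot)$ vanishes on the kernel of $\varphi\mapsto\int_S\operatorname{div}\varphi$. It is therefore a multiple of that functional, so $\mathbf A_\omega$ is a pressure mode. The same argument with $\sin\omega t$ applies to $\mathbf B_\omega$. Hence $(y^\infty,y_t^\infty)(0)\in\mathcal P$.

*Each amplitude and phase converges.* Let $a_k=(y,\phi_k)$. By the elastic equation and (1.7) with $\varphi=y$,
$$a_k''+\omega_k^2a_k=-p_k\,m(t).$$
By (6.4) and Lemma 7, $m\in L^1(0,\infty)$. Variation of constants gives a solution $\tilde a_k$ of $\tilde a_k''+\omega_k^2\tilde a_k=0$ such that $a_k-\tilde a_k$ and its derivative tend to zero.

The field $w-\xi$ is bounded in $H_0^1(S)^3$, and it differs from $y$ by $\xi-c_\infty$, which tends to zero in $H^1(S)$. Apply Bessel's inequality to finite sums and let $t\to\infty$. This gives
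$$\sum_k\big(\omega_k^2\tilde a_k^2+(\tilde a_k')^2\big)<\infty .$$
So $W=\sum_k\tilde a_k\phi_k$ is a pressure wave. The series for $(W,W_t)$ converges uniformly in time, so its orbit is precompact in $\mathcal P$.

The orbit of $(y-W,y_t-W_t)$ is therefore precompact. Each of its limit points lies in $\mathcal P$, and both components are $L^2$-orthogonal to every $\phi_k$. The only limit point is zero, which proves the theorem. ∎
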